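\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}

\title{Uniqueness for the Vaigant--Kazhikhov equations\\ with large discontinuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-dimensional compressible Navier--Stokes equations with constant shear viscosity and bulk viscosity $\rho^\beta$ have global solutions for large data. These solutions are known to be unique when the density has a gradient in some $L^q$, $q>2$. For large densities that are only bounded, existence alone has been available. We settle the uniqueness question.

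For all $\beta>1$ and all adiabatic exponents $\gamma>1$, a bounded nonnegative density and an $H^1$ velocity on the torus generate exactly one finite energy weak solution. The data may be arbitrarily large and may contain vacuum, and competing solutions are not assumed to have bounded density. The velocity need not be Lipschitz, but its gradient lies in a Yudovich class. We prove a family of stability estimates indexed by an exponent $p$ and let $p\to\infty$. The discontinuous viscosity is handled by a corrector built from the effective flux, together with a time-weighted estimate of third order.
\end{abstract}

\section{Introduction}

The model of Vaigant and Kazhikhov \cite{VK} has received much attention, because it describes a viscous gas in two dimensions and can nevertheless be solved globally for large data. On the torus $\T=\mathbb R^2/\mathbb Z^2$ it takes the form
\begin{equation}\label{CNS}\tag{\textbf{CNS}}
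\begin{cases}
\rho_t+\dvg(\rho u)=0,\\
(\rho u)_t+\dvg(\rho u\otimes u)+\n P(\rho)=\mu\Delta u+\n\big((\mu+\lambda(\rho))\dvg u\big).
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, $\mu>0$ is a constant, and
\[
P(\rho)=\rho^\gamma,\qquad \lambda(\rho)=\rho^\beta,\qquad \gamma>1 .
\]
Viscosity does not smooth out jumps of the density, so discontinuous data are natural for this system. They lead to the following question:
\begin{center}
{\it Does a large initial density that is bounded, and has no further regularity,\\[4pt] determine the flow uniquely?}
\end{center}

We prescribe
\begin{equation}\label{ini}
\rho|_{t=0}=\rho_0,\qquad (\rho u)|_{t=0}=\rho_0u_0 ,
\end{equation}
and write $\nu(\rho)=2\mu+\lambda(\rho)$, $\n^\perp=(-\partial_2,\partial_1)$, $\curl u=\n^\perp\cdot u$ and $\dot f=f_t+u\cdot\n f$. Integrals without a domain are taken over $\T$. Three properties of smooth solutions will be used throughout.
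\begin{description}
\item[$\bullet$ Conservation of mass:] $\int\rho(t)=\int\rho_0$.
\item[$\bullet$ Energy balance:] with $H(\rho)=\rho^\gamma/(\gamma-1)$,
\begin{equation}\label{energy}
\int\Big(\tfrac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^t\!\!\int\Big(\mu|\curl u|^2+\nu(\rho)|\dvg u|^2\Big)=\int\Big(\tfrac12\rho_0|u_0|^2+H(\rho_0)\Big).
\end{equation}
\item[$\bullet$ Elliptic structure:] the effective flux $G=\nu(\rho)\dvg u-P(\rho)$ and the vorticity $\omega=\curl u$ satisfy
\begin{equation}\label{flux}
\rho\dot u=\n G+\mu\n^\perp\omega,\qquad \dvg u=\frac{G+P(\rho)}{\nu(\rho)} .
\end{equation}
\end{description}

Global strong solutions were constructed in \cite{VK} for $\beta>3$ and positive density. Jiu, Wang and Xin \cite{JWX} allowed vacuum, and Huang and Li \cite{HL} reached $\beta>4/3$. Recently Fan, Jiang, Li and L\"u \cite{FJLL} covered all $\beta>1$, and the case $\beta=1$ was treated in \cite{FHL,LLY}. Strong solutions are unique, but their density has a gradient in $L^q$ with $q>2$ and is therefore continuous. For $\rho_0\in L^\infty$ and $u_0\in H^1$, Huang and Li \cite[Theorem 1.2]{HL} proved that at least one global weak solution exists if $\beta>4/3$; see also Perepelitsa \cite{Per}. To our knowledge, uniqueness of these solutions has remained open for every $\beta$.

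More is known when both viscosities are constant. Solutions with bounded density go back to Hoff \cite{Hoff95} and Desjardins \cite{Des}. Their uniqueness was studied by Hoff \cite{Hoff06}, by Danchin and Mucha \cite{DM23} for linear pressure, and by Danchin, Fanelli and Paicu \cite{DFP} under tangential regularity of the density. The closest earlier result is that of Pescatore and Violini \cite{PV}, who proved uniqueness on $\T$ for general pressure laws within the regularity class of \cite{DM23}. Global existence in \cite{DM23} requires a bulk viscosity that is large in terms of the data. The weak--strong uniqueness theorems of Germain \cite{Ger} and of Feireisl, Jin and Novotn\'y \cite{FJN} apply to general finite energy solutions, but they require a gradient bound on the reference density. For density-dependent viscosities, Zodji \cite{Zod} constructed unique solutions with piecewise H\"older density under smallness assumptions. His uniqueness proof uses Lagrangian coordinates and a Lipschitz velocity.

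Two obstacles appear for \eqref{CNS} with bounded density. First, $\dvg u$ is at best bounded, so one cannot expect $\n u\in L^1(0,T;L^\infty)$. Second, the density enters the principal part. For two solutions $(\rho,u)$ and $(r,U)$, the difference of the momentum equations contains
\begin{equation}\label{bad}
\n\big((\lambda(\rho)-\lambda(r))\dvg U\big).
\end{equation}
The mass equation controls $\lambda(\rho)-\lambda(r)$ only in a space of negative order. In such a space it cannot be multiplied by the discontinuous function $\dvg U$, and there is still a gradient in front.

Our approach to the first obstacle has a parallel in the work of Adogbo, Mucha and Szlenk \cite{AMS} on incompressible flows with unbounded density. They replace a missing $L^\infty$ bound by a growth condition on $L^p$ norms, prove one estimate for each $p$, and choose $p$ large at the end, as in the argument of Yudovich \cite{Yud}. Time-weighted estimates and a shift of integrability supply the regularity of the velocity. We apply a similar scheme to $\n u$, which is the unbounded quantity in our problem. The second obstacle has no counterpart in \cite{AMS} and needs a separate construction.

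\section{The Results}

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, and $L^p(X)$ for $L^p(0,T;X)$. We fix the exponents
\[
s=\frac{2\gamma}{\gamma+1}\in(1,2),\qquad \sigma=s'=\frac{2\gamma}{\gamma-1},\qquad q=2\sigma .
\]
As in \cite{HL,FJLL}, the mass is normalized, and the data satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^\infty(\T),\qquad \int\rho_0=1,\qquad u_0\in H^1(\T).
\end{equation}

\begin{defi}\label{def:weak}
A pair $(\rho,u)$ is a \emph{finite energy solution} on $[0,T]$ if:
\begin{itemize}
\item[(i)] $0\le\rho\in C([0,T];L^1)\cap L^\infty(L^\gamma)$, $u\in L^2(H^1)$, $\rho u\in C_w([0,T];L^s)$ and $\lambda(\rho)\in L^1(L^1)$;
\item[(ii)] for almost every $t$, \eqref{energy} holds with $\le$ in place of $=$;
\item[(iii)] \eqref{ini} holds, and \eqref{CNS} is satisfied in the sense of distributions, as is
\[
b(\rho)_t+\dvg(b(\rho)u)=\big(b(\rho)-\rho b'(\rho)\big)\dvg u
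\]
for every $b\in C^1([0,\infty))$ that is constant for large arguments.
\end{itemize}
It is called \emph{regular} if, in addition, the following quantity is finite:
\begin{equation}\label{class}
\begin{split}
\|\rho\|_{L^\infty(L^\infty)}+\|u\|_{L^\infty(H^1)}&+\|(G,\omega)\|_{L^2(H^1)}+\|\sqrt t\,(G,\omega)\|_{L^\infty(H^1)}\\
&+\|\sqrt t\,\dot u\|_{L^2(H^1)}+\|t\,\dot u\|_{L^\infty(H^1)}+\|t\,\dot G\|_{L^2(H^1)} .
\end{split}
\end{equation}
\end{defi}

Conditions (i)--(iii) describe the class of Lions and Feireisl (see \cite{Lions,FJN}). The only addition is $\lambda(\rho)\in L^1(L^1)$, which together with (ii) makes the viscous stress integrable. Note that \eqref{class} contains no derivative of $\rho$ or of $\dvg u$.

Here is the main theorem.

\begin{thm}\label{thm:main}
Let $\mu>0$, $\beta>1$, $\gamma>1$ and $T>0$. For all data satisfying \eqref{data}, system \eqref{CNS} has exactly one finite energy solution on $[0,T]$. This solution is regular and satisfies \eqref{energy} with equality. The quantity \eqref{class} is bounded in terms of $\mu,\beta,\gamma,T,\|\rho_0\|_\infty$ and $\|u_0\|_{H^1}$ only.

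Moreover, suppose that $(\rho_0^n,u_0^n)$ satisfy \eqref{data}, that $\rho_0^n$ is bounded in $L^\infty$ and tends to $\rho_0$ in $L^1$, and that $u_0^n\rightharpoonup u_0$ in $H^1$. Then the corresponding solutions converge to $(\rho,u)$ in $C([0,T];L^p)\times L^2(H^1)$ for every $p<\infty$.
\end{thm}

\begin{rmq}
Since $T$ is arbitrary, the solution is global. The density $\rho_0$ may be, for example, the normalized characteristic function of any set of positive measure. Existence rests on the density bound of \cite{HL} for $\beta>4/3$ and of \cite{FJLL} for $\beta>1$, which we quote in Proposition \ref{prop:known}. Our contribution is uniqueness, the last two bounds in \eqref{class}, and continuous dependence.
\end{rmq}

The uniqueness statement follows from a second theorem, whose proof does not use \cite{HL,FJLL}.

\begin{thm}\label{thm:ws}
Let $\mu>0$, $\beta\ge1$ and $\gamma>1$. Let $(r,U)$ be a regular solution and $(\rho,u)$ a finite energy solution of \eqref{CNS} on $[0,T]$, with the same data satisfying \eqref{data}. Then $\rho=r$ and $u=U$.
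\end{thm}

We now outline the proofs. Let $G$ be the effective flux of the regular solution. By \eqref{flux}, $\dvg U=g(t,x,r)$, where
\[
g(t,x,\xi)=\frac{G(t,x)+P(\xi)}{\nu(\xi)} .
\]
The function $g$ is weakly differentiable in $(t,x)$, and all the discontinuity of $\dvg U$ enters through the argument $\xi=r$. (In the proof, $P$ is truncated at large densities.) The argument has three parts.
\begin{description}
\item[$\bullet$ The corrector.] We compare $u$ with $U+\psi$, where $\psi=\n\Delta^{-1}\big(g(t,x,\rho)-g(t,x,r)\big)$. This removes both \eqref{bad} and the difference of the pressures from the relative energy inequality of \cite{Ger,FJN}. For constant $\lambda$, the construction reduces to the effective velocity of Hoff \cite{Hoff02} and Haspot \cite{Has}. For variable $\lambda$, the material derivative of $\psi$ contains $\dot G\,(1/\nu(\rho)-1/\nu(r))$. This is why we need $t\dot G\in L^2(H^1)$, which is one order beyond the weighted estimates of \cite{Hoff95,DM19,AMS}.
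\item[$\bullet$ The densities.] Negative norms of $\rho-r$ were used in \cite{Hoff06,DM23}. Here we must control $b(\rho)-b(r)$ in $W^{-1,q}$ for many nonlinear functions $b$. We estimate all of them at once, by duality with a transport equation in the variables $(x,\xi)$.
\item[$\bullet$ The limit $p\to\infty$.] We have $\|\n U(t)\|_p\le Cp\,t^{-2/3}$. Mollifying $U$ at scale $e^{-p}$ produces an error of size $e^{-p}$, which the flow amplifies by at most $e^{Cpt^{1/3}}$. For small $t$ the product tends to zero as $p\to\infty$.
\end{description}

\section{Sobolev regularity}

The following known result is our starting point. It is contained in \cite[Theorem 1.1]{FJLL}. For $\beta>4/3$ it was proved earlier in \cite[Theorem 1.1 and Section 3]{HL}.

\begin{prop}\label{prop:known}
Let $\beta>1$ and $\gamma>1$. Assume \eqref{data} and $\rho_0\in W^{1,4}$. Then \eqref{CNS} has a unique global strong solution. For every $T>0$ it satisfies $\rho\in C([0,T];W^{1,4})$, $u\in L^1(W^{2,4})$, $\sqrt t\,u\in L^2(W^{2,4})$, and
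\begin{equation}\label{level1}
\sup_{0<t\le T}\big(\|\rho\|_\infty+\|u\|_{H^1}\big)+\int_0^T\|\sqrt\rho\,\dot u\|_2^2\,dt\le C,
\end{equation}
where $C$ depends only on $\mu,\beta,\gamma,T$ and an upper bound for $\|\rho_0\|_\infty+\|u_0\|_{H^1}$.
\end{prop}

If the data are smooth and $\rho_0>0$, this solution is smooth and has positive density; see Appendix \ref{app:smooth}. Consider such a solution, and put
\[
a=\dot u,\qquad \Lambda=1+|\n u| .
\]
Until the end of the proof of Proposition \ref{prop:weighted}, constants have the same dependence as in \eqref{level1}. We have $\|G\|_2+\|\omega\|_2\le C$. For each fixed $p\in[2,\infty)$, elliptic estimates applied to \eqref{flux} and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{elliptic}
\|\n(G,\omega)\|_p\le C_p\|\rho a\|_p,\qquad
\|\Lambda\|_p\le C_p\big(1+\|(G,\omega)\|_p\big)\le C_p\big(1+\|\sqrt\rho\,a\|_2\big)^{1-2/p}.
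\end{equation}
In particular $(G,\omega)$ is bounded in $L^2(H^1)$.

\section{Weighted estimates}

We now bound the remaining terms of \eqref{class}.

\begin{prop}[Estimates of material derivatives]\label{prop:weighted}
For a smooth solution with positive density, the quantity \eqref{class} is bounded by a constant with the same dependence as in \eqref{level1}.
\end{prop}

\begin{proof}
Write $D_t=\partial_t+u\cdot\n$, $(\n u)_{ij}=\partial_ju_i$ and $\bA M=\mu M+(\mu+\lambda(\rho))(\operatorname{tr}M)I$. The momentum equation is $\rho a=\dvg(\bA\n u-P I)$. We apply $\partial_t+\dvg(u\,\cdot)$ to it and use
\begin{gather*}
\partial_t\partial_j\varphi+\dvg(u\,\partial_j\varphi)=\partial_j(\dot\varphi+\varphi\dvg u)-\dvg(\varphi\,\partial_ju),\\
D_t\n u=\n a-\n u\n u,\qquad D_tc(\rho)=-\rho c'(\rho)\dvg u .
\end{gather*}
This gives
\begin{equation}\label{eq:a}
\rho\dot a=\dvg(\bA\n a+f).
\end{equation}
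Each entry of $f$ is a linear combination of monomials of degree one or two in $\n u$, multiplied by $1$, $\rho^\beta$ or $\rho^\gamma$. Hence
\begin{equation}\label{f}
|f|\le C\Lambda^2,\qquad |\dot f|\le C\big(\Lambda|\n a|+\Lambda^3\big).
\end{equation}
The same rules, applied to the definitions of $G$ and $\omega$ and to \eqref{flux}, yield
\begin{equation}\label{Gdot}
\begin{gathered}
|\dot G-\nu(\rho)\dvg a|+|\dot\omega-\curl a|\le C\Lambda^2,\\
|\n\dot G+\mu\n^\perp\dot\omega-\rho\dot a|\le C\Lambda\,|\n(G,\omega)| .
\end{gathered}
\end{equation}

\textbf{Step 1.} Test \eqref{eq:a} by $a$. By \eqref{f} and \eqref{elliptic},
\[
\frac{d}{dt}\|\sqrt\rho\,a\|_2^2+\mu\|\n a\|_2^2\le C\|\Lambda\|_4^4\le C\big(1+\|\sqrt\rho\,a\|_2^2\big).
\]
Multiply by $t$ and integrate. Using \eqref{level1}, \eqref{elliptic} and the Poincar\'e inequality \eqref{poincare}, we find
\begin{equation}\label{level2}
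\sup_{t\le T}t\big(\|\sqrt\rho\,a\|_2^2+\|(G,\omega)\|_{H^1}^2\big)+\int_0^Tt\|a\|_{H^1}^2\,dt\le C,\qquad
\|\Lambda\|_p\le C_p\,t^{\frac1p-\frac12}.
\end{equation}

\textbf{Step 2.} Test \eqref{eq:a} by $\dot a$, and note that $\n\dot a=D_t\n a+\n a\n u$. The functional
\[
\mathcal A=\int\Big(\tfrac12\bA\n a:\n a+f:\n a\Big)
\]
then satisfies, by \eqref{f},
\begin{equation}\label{A}
\mathcal A'+\|\sqrt\rho\,\dot a\|_2^2\le C\int\big(\Lambda|\n a|^2+\Lambda^3|\n a|\big)\le C\int\big(\Lambda|\n a|^2+\Lambda^5\big).
\end{equation}
Since $\|f\|_2^2\le C/t$, we also have
\begin{equation}\label{Aequiv}
\tfrac\mu4\|\n a\|_2^2-Ct^{-1}\le\mathcal A\le C\|\n a\|_2^2+Ct^{-1}.
\end{equation}
Let $Z=(\dot G,\dot\omega)$. From \eqref{Gdot}, \eqref{level2} and $\|\n(G,\omega)\|_4\le C\|a\|_{H^1}$ we obtain
\begin{equation}\label{Z}
\|Z\|_2\le C\big(\|a\|_{H^1}+t^{-\frac12}\big),\qquad
\|\n Z\|_2\le C\big(\|\sqrt\rho\,\dot a\|_2+t^{-\frac14}\|a\|_{H^1}\big).
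\end{equation}
The first line of \eqref{Gdot} also bounds $\dvg a$ and $\curl a$ in terms of $Z$. Therefore
\[
\int\Lambda|\n a|^2\le\|\Lambda\|_2\|\n a\|_4^2\le C\big(\|Z\|_4^2+\|\Lambda\|_8^4\big)\le C\|Z\|_2\|Z\|_{H^1}+Ct^{-\frac32}.
\]
Moreover $\|\Lambda\|_5^5\le Ct^{-3/2}$. By \eqref{Z} and Young's inequality, \eqref{A} becomes
\[
\mathcal A'+\tfrac12\|\sqrt\rho\,\dot a\|_2^2\le Ct^{-\frac12}\|a\|_{H^1}^2+Ct^{-\frac32}.
\]
Together with \eqref{Aequiv}, this gives
\[
(t^2\mathcal A)'+\tfrac12t^2\|\sqrt\rho\,\dot a\|_2^2\le C\big(1+t\|a\|_{H^1}^2\big).
\]
The right-hand side is integrable by \eqref{level2}. Thus $t\n a$ is bounded in $L^\infty(L^2)$, and $t\sqrt\rho\,\dot a$ is bounded in $L^2(L^2)$. By \eqref{poincare} and \eqref{Z}, we get the bounds for $ta$ in $L^\infty(H^1)$ and for $t\dot G$ in $L^2(H^1)$.
\end{proof}

\subsection{Shift of integrability}

The next lemma turns the weighted bounds into a Yudovich-type bound for the velocity gradient.

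\begin{lem}\label{lem:shift}
Let $(r,U)$ be a regular solution, with effective flux $G$, vorticity $\omega$ and acceleration $a=U_t+U\cdot\n U$. Then:
\begin{itemize}
\item[(a)] $ra=\n G+\mu\n^\perp\omega$.
\item[(b)] For all $p\in[2,\infty)$, with $C$ independent of $p$,
\begin{equation}\label{yudovich}
\|G\|_\infty+\|\omega\|_\infty+\|\dvg U\|_\infty+\frac1p\|\n U\|_p\le Ct^{-\frac23}.
\end{equation}
\item[(c)] For $t_0>0$, both $U$ and $G$ belong to $L^\infty(t_0,T;W^{1,4})\cap H^1(t_0,T;L^2)$. In particular they are continuous on $(0,T]\times\T$.
\item[(d)] There are $t_n\to0$ and $U_*\in H^1$ such that $U(t_n)\to U_*$ in every $L^p$, $p<\infty$, and $\rho_0U_*=\rho_0u_0$. The energy balance \eqref{energy} holds for all $t\in(0,T]$.
\end{itemize}
The bounds in (b) and (c) depend on the solution only through \eqref{class}.
\end{lem}

\begin{proof}
We have $\dvg U=(G+P(r))/\nu(r)$, and the Calder\'on--Zygmund inequality gives
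\begin{equation}\label{CZ}
\|\n U\|_p\le Cp\big(\|\dvg U\|_p+\|\omega\|_p\big),\qquad 2\le p<\infty .
\end{equation}
So $\n U$ and $U_t=a-U\cdot\n U$ lie in $L^\infty(t_0,T;L^p)$ for all $p<\infty$. We may therefore use smooth multiples of $U$ as test functions in the mass equation, and (a) follows.

By (a), $\|\n(G,\omega)\|_4\le C\|a\|_4\le C/t$. The inequality $\|\varphi\|_\infty\le C\|\varphi\|_2^{1/3}\|\varphi\|_{W^{1,4}}^{2/3}$ and \eqref{CZ} then give (b). Since $G_t=\dot G-U\cdot\n G$, we also get (c).

Finally, $U(t)$ is bounded in $H^1$, so it converges along some sequence $t_n\to0$ in every $L^p$. The limit satisfies $\rho_0U_*=\rho_0u_0$ by \eqref{ini}. Testing (a) by $U$ and using $\frac d{dt}\int H(r)=-\int P(r)\dvg U$ gives the energy balance between $t_n$ and $t$. We let $n\to\infty$.
\end{proof}

\section{Comparison of two solutions}\label{sec:comp}

In this section $(r,U)$ and $(\rho,u)$ are as in Theorem \ref{thm:ws}. The quantities $G,\omega,a$ and $\dot G=G_t+U\cdot\n G$ refer to $(r,U)$. Constants may depend on $\mu,\beta,\gamma,T$, on the data and on $(r,U)$, but \emph{not on the exponent $p$} introduced in Lemma \ref{lem:density}. We set
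\[
\kappa(t)=1+\|(G,\omega)\|_{H^1}+\sqrt t\,\|a\|_{H^1}+t\|\dot G\|_{H^1},\qquad \kappa\in L^2(0,T).
\]
By \eqref{CZ}, $\|\n U\|_q+\|G\|_q\le C\kappa$.

\subsection{The corrector}

Choose $C_*$ such that $\|G(t)\|_\infty\le2\mu C_*t^{-2/3}$, and put
\[
K(t)=\|r\|_{L^\infty(L^\infty)}\exp\big(3C_*t^{1/3}\big),\qquad R=2K(T).
\]
Let $\zeta$ be a smooth, concave, nondecreasing function with $\zeta(\xi)=\xi$ on $[0,1]$, which is constant on $[3,\infty)$. Let $\zeta_k(\xi)=k\zeta(\xi/k)$. We split the pressure and the potential energy as follows:
\[
\Pi=P\circ\zeta_R,\qquad P_+=P-\Pi,\qquad H_+(\xi)=\xi\int_0^\xi\frac{P_+(y)}{y^2}\,dy .
\]
Both $P_+$ and $H_+$ are nonnegative and vanish on $[0,R]$. The function $H_0=H-H_+$ is $C^1$, is affine for $\xi\ge3R$, and satisfies $\xi H_0'-H_0=\Pi$. Since $P_+\le P=(\gamma-1)(H_++H_0)$, we have
\begin{equation}\label{Pplus}
P_+(\xi)\le C\big(H_+(\xi)+\xi\mathbf 1_{\xi>R}\big).
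\end{equation}

For a function $\Phi(t,x,\xi)$ we write $\Phi(\rho)$ for $\Phi(t,x,\rho(t,x))$, and
\[
\delta\Phi=\Phi(\rho)-\Phi(r),\qquad \Phi^\sharp=\Phi-\xi\partial_\xi\Phi .
\]
We also write $\delta u=u-U$. Let $\cB$ be the algebra of all $b\in C^1([0,\infty))$ with
\[
\|b\|_{\cB}=\sup_{\xi\ge0}\big(|b(\xi)|+|\xi b'(\xi)|\big)<\infty .
\]
Since $\beta\ge1$ and $\gamma>1$, the functions $b_1=1/\nu$, $b_2=\Pi/\nu$, $b_1^\sharp$ and $b_2^\sharp$ all belong to $\cB$. Define
\[
g(t,x,\xi)=\frac{G(t,x)+\Pi(\xi)}{\nu(\xi)}=G\,b_1+b_2,\qquad m(t)=\int\delta g,
\]
\[
\psi=\n\Delta^{-1}\delta g,\qquad W=U+\psi,\qquad z=u-W,\qquad \theta=\dvg z-m .
\]
Here $\Delta^{-1}$ first removes the mean. As $r\le R$, we have $\dvg U=g(r)$, and hence
\begin{equation}\label{identities}
\dvg W=g(\rho)-m,\qquad \dvg u=g(\rho)+\theta,\qquad \nu(\rho)\dvg u-\Pi(\rho)=G+\nu(\rho)\theta .
\end{equation}
Because $|g|\le C(1+|G|)$,
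\begin{equation}\label{Wbounds}
\|\psi\|_{H^1}+|m|\le C,\qquad \|\n W\|_q\le C\kappa,\qquad \|\dvg W\|_\infty\le Ct^{-\frac23}.
\end{equation}
In particular $z\in L^2(H^1)$.

We measure the distance between the densities by
\[
N(t)=\sup\Big\{\int\delta b\;\varphi\ :\ \|b\|_{\cB}\le1,\ \varphi\in C^\infty(\T),\ \|\varphi\|_{W^{1,q'}}\le1\Big\},\qquad
Y(t)=\Big(\int_{\{\rho>R\}}\rho\Big)^{\frac12}.
\]
The function $N$ is bounded and lower semicontinuous. Recall that $\|G\|_{H^1}\le Ct^{-1/2}$. By duality, \eqref{yudovich} and the product estimate \eqref{prod1},
\begin{equation}\label{psi}
\|\psi\|_q\le Ct^{-\frac23}N,\qquad |m|\le Ct^{-\frac12}N .
\end{equation}
Since $\delta u=z+\psi$, it follows that
\begin{equation}\label{du}
\|\delta u\|_q+\|\theta\|_2\le C\big(\|z\|_{H^1}+t^{-\frac23}N\big).
\end{equation}

Finally, let $\Phi$ be as in Lemma \ref{lem:chain}. Apply that lemma to both solutions and subtract. By \eqref{identities},
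\begin{equation}\label{master}
\Big[\int\delta\Phi\Big]_{t_0}^{t}=\int_{t_0}^t\!\int\delta\big(\partial_t\Phi+U\cdot\n_x\Phi+g\,\Phi^\sharp\big)+\int_{t_0}^t\!\int\big(\delta u\cdot\n_x\Phi+\theta\,\Phi^\sharp\big)(\rho).
\end{equation}

\subsection{Estimates for the densities}

\begin{lem}\label{lem:density}
There are constants $C_1$ and $C$ such that, for every $p\ge2$, the weight $w(t)=\exp(-3C_1p\,t^{1/3})$ satisfies
\begin{equation}\label{Dest}
w(t)\big(N(t)+Y(t)\big)\le C\int_0^t\big(w\|z\|_{H^1}+e^{-p}\kappa\big)\,d\tau,\qquad 0<t\le T .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: mollification.} Let $\eps=e^{-p}$. Let $U^\eps$ and $G^\eps$ be standard mollifications in $x$ at scale $\eps$, and let $g^\eps=G^\eps b_1+b_2$. By \eqref{yudovich}, at time $\tau$,
\[
\|\n U^\eps\|_\infty\le C\eps^{-2/p}\|\n U\|_p\le C_1p\,\tau^{-\frac23}.
\]
This defines $C_1$. We also have
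\begin{equation}\label{moll}
|\dvg U^\eps|+|g^\eps|+|\xi\partial_\xi g^\eps|\le C\tau^{-\frac23},\qquad
\|U-U^\eps\|_q+\|G-G^\eps\|_2\le C\eps\kappa .
\end{equation}

\textbf{Step 2: the dual problem.} Fix $t$, and fix $b$ and $\varphi$ as in the definition of $N$. For $0<\tau\le t$, let $(X,\Xi)$ solve on $[\tau,t]$
\[
X'=U^\eps(\cdot,X),\qquad \Xi'=-\Xi\,g^\eps(\cdot,X,\Xi),\qquad (X,\Xi)(\tau)=(x,\xi),
\]
and set
\[
\Phi(\tau,x,\xi)=\varphi(X(t))\,b(\Xi(t))\exp\Big(\int_\tau^tg^\eps(\tau',X,\Xi)\,d\tau'\Big).
\]
By Lemma \ref{lem:shift}(c), $\Phi$ is $C^1$ on $(0,t]\times\T\times[0,\infty)$. It solves
\begin{equation}\label{dual}
\partial_\tau\Phi+U^\eps\cdot\n_x\Phi+g^\eps\Phi^\sharp=0,\qquad \Phi(t)=\varphi\, b .
\end{equation}

The flow $X$ does not depend on $\xi$. On $[\tau,t]$ it satisfies $|\n_xX|\le w(\tau)/w(t)$, and its Jacobian lies between $1/C$ and $C$. For $\xi>0$ we have $(\log\Xi)'=-g^\eps$. By \eqref{moll}, the right-hand side is Lipschitz in $\log\Xi$, with a constant that is integrable in time. Gronwall's lemma therefore gives, on $[\tau,t]$,
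\[
|\xi\partial_\xi\log\Xi|\le C,\qquad |\n_x\log\Xi|\le C\frac{w(\tau)}{w(t)}\,\Gamma(x),\qquad
\Gamma(x)=\int_\tau^t|\n G^\eps|(\tau',X(\tau'))\,d\tau' .
\]
Differentiating the formula for $\Phi$, we obtain for all $\xi\ge0$
\[
|\Phi|+|\xi\partial_\xi\Phi|\le C|\varphi(X(t))|,\qquad
|\n_x\Phi|\le C\frac{w(\tau)}{w(t)}\Big(|\n\varphi|(X(t))+|\varphi(X(t))|\,\Gamma\Big).
\]
The Jacobian bound gives $\|\Gamma\|_2\le C\int_0^T\|\n G\|_2\le C$. Also, $W^{1,q'}$ embeds in $L^\ell$, where $1/\ell=1/q'-1/2$ and $\ell>2$. Hence
\begin{equation}\label{Phi}
\big\|\sup_\xi|\Phi^\sharp(\tau)|\big\|_2\le C,\qquad \big\|\sup_\xi|\n_x\Phi(\tau)|\big\|_{q'}\le C\frac{w(\tau)}{w(t)} .
\end{equation}

\textbf{Step 3: the bound for $N$.} We use $\Phi$ in \eqref{master}. By \eqref{dual},
\[
\partial_\tau\Phi+U\cdot\n_x\Phi+g\,\Phi^\sharp=(U-U^\eps)\cdot\n_x\Phi+(G-G^\eps)\,b_1\Phi^\sharp .
\]
For fixed $p$ and $\varphi$, equation \eqref{dual} also shows that $|\partial_\tau\Phi|\le C_{p,\varphi}\tau^{-2/3}$. So $\Phi(t_0)$ converges uniformly, as $t_0\to0$, to a bounded continuous function of $(x,\xi)$. Both densities tend to $\rho_0$ in $L^1$, and therefore $\int\delta\Phi(t_0)\to0$. Using \eqref{moll} and \eqref{Phi}, and taking the supremum over $b$ and $\varphi$, we arrive at
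\[
w(t)N(t)\le C\int_0^tw\big(\eps\kappa+\|\delta u\|_q+\|\theta\|_2\big)\,d\tau .
\]
Now \eqref{du} and Gronwall's lemma, with the integrable coefficient $\tau^{-2/3}$, give \eqref{Dest} for $N$.

\textbf{Step 4: the bound for $Y$.} Let $\chi(y)$ equal $0$ on $[0,1]$, $(y-1)^2$ on $[1,2]$, and $2y-3$ on $[2,\infty)$. Then $\chi\in C^1$ and $0\le y\chi'-\chi\le3\sqrt\chi$. Put
\[
I(t)=\int K(t)\,\chi\big(\rho/K(t)\big).
\]
This function is continuous, and $I(0)=0$. Apply Lemma \ref{lem:chain} to $K\chi(\xi/K)-2\xi$ and use conservation of mass. With $y=\rho/K$, we get
\[
I(t)-I(t_0)=-\int_{t_0}^t\!\int K\,\big(y\chi'(y)-\chi(y)\big)\Big(\frac{K'}K+g(\rho)+\theta\Big).
\]
Since $\Pi\ge0$ and $\nu\ge2\mu$, we have $g\ge-C_*\tau^{-2/3}=-K'/K$. Letting $t_0\to0$, we find $I(t)\le C\int_0^t\sqrt I\,\|\theta\|_2$, and so $\sqrt{I(t)}\le C\int_0^t\|\theta\|_2$.

For $\xi>R$ we have $K\chi(\xi/K)\ge\xi/2$, so $Y^2\le2I$. As $w$ is decreasing, $w(t)Y(t)\le C\int_0^tw\|\theta\|_2$. We conclude by \eqref{du} and Step 3.
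\end{proof}

From now on we write $D=N+Y$. The Cauchy--Schwarz inequality and Hardy's inequality, applied to \eqref{Dest}, give
\begin{equation}\label{hardy}
\sup_{0<\tau\le t}\frac{wD}{\sqrt\tau}+\Big\|\frac{wD}{\tau}\Big\|_{L^2(0,t)}\le C\Big(\big\|w\|z\|_{H^1}\big\|_{L^2(0,t)}+e^{-p}\Big).
\end{equation}
Taking $p=2$, we see that $D/\sqrt t$ is bounded and that $D/t\in L^2(0,T)$.

\subsection{Estimates for the velocities}

\begin{lem}\label{lem:corrector}
The field $\mathcal R=W_t+u\cdot\n W-a$ satisfies, for almost every $t$,
\[
\|\mathcal R\|_\sigma\le C\kappa\Big(\|z\|_{H^1}+\frac Nt\Big).
\]
\end{lem}

\begin{proof}
We have $\mathcal R=\delta u\cdot\n W+\psi_t+U\cdot\n\psi$. To compute $\psi_t$, take $\Phi=\varphi g$ in \eqref{master}, with $\varphi\in C_c^\infty((0,T)\times\T)$. This is allowed: by Lemma \ref{lem:shift}(c), the factor $G$ in $\Phi$ can be approximated by smooth functions in $H^1_{loc}((0,T)\times\T)$, and every term passes to the limit. The result is
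\[
\partial_t\delta g+\dvg(U\delta g)=h_1+h_2-\dvg\big(g(\rho)\,\delta u\big),
\]
where
\[
h_1=\dot G\,\delta b_1+\delta(gg^\sharp),\qquad h_2=b_1(\rho)\,\delta u\cdot\n G+\theta\,g^\sharp(\rho).
\]

Let $\mathbb Q=\n\Delta^{-1}\dvg$ and $\mathbb P=\mathrm{Id}-\mathbb Q$. Since $\psi$ is a gradient, $U\cdot\n\psi=\n(U\cdot\psi)-\sum_k\psi_k\n U_k$. Also, the field
\[
U\cdot\n\psi-U\dvg\psi+\psi\dvg U-\psi\cdot\n U
\]
is the divergence of an antisymmetric matrix, so $\mathbb Q$ annihilates it. With $\delta g=\dvg\psi+m$, these two facts give
\[
\begin{split}
\psi_t+U\cdot\n\psi={}&\n\Delta^{-1}(h_1+h_2)-\mathbb P\Big(\sum_k\psi_k\n U_k\Big)\\
&-\mathbb Q\big(mU+g(\rho)\,\delta u+\psi\dvg U-\psi\cdot\n U\big).
\end{split}
\]

Recall that $q=2\sigma$. By H\"older's inequality and \eqref{Wbounds}, the terms with $\mathbb P$ and $\mathbb Q$ and the term $\delta u\cdot\n W$ are bounded in $L^\sigma$ by
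\[
C\kappa\big(\|\delta u\|_q+\|\psi\|_q+|m|\big).
\]
The operator $\n\Delta^{-1}$ maps $L^\ell$ to $L^\sigma$ for $1/\ell=1/2+1/\sigma$. Thus
\[
\|\n\Delta^{-1}h_2\|_\sigma\le C\|\n G\|_2\|\delta u\|_\sigma+C\big(1+\|G\|_\sigma\big)\|\theta\|_2\le C\kappa\big(\|\delta u\|_q+\|\theta\|_2\big).
\]
Finally, $h_1$ is a sum of four terms $F\,\delta b$, with $b\in\cB$ and $F\in\{\dot G,G^2,G,1\}$. In each case $\|F\|_{H^1}\le C\kappa/t$; for $F=G^2$ this uses \eqref{yudovich}. By duality and \eqref{prod2},
\[
\|\n\Delta^{-1}(F\,\delta b)\|_\sigma\le C\|F\|_{H^1}N\le C\kappa\,\frac Nt .
\]
The lemma now follows from \eqref{psi} and \eqref{du}.
\end{proof}

\begin{prop}[Relative energy]\label{prop:rel}
Let $\cE=\int\big(\frac12\rho|z|^2+H_+(\rho)\big)$. Then $\cE\in L^\infty(0,T)$, and for almost every $t$
\begin{equation}\label{rel}
\cE(t)+\mu\int_0^t\|\n z\|_2^2\,d\tau\le C\int_0^tJ\,d\tau,
\end{equation}
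where
\[
J=\|\nu(\rho)\|_1\frac{D^2}\tau+\tau^{-\frac23}\big(\cE+D^2\big)+\kappa\frac D{\sqrt\tau}\|z\|_{H^1}+\kappa\sqrt\cE\Big(\|z\|_{H^1}+\frac D\tau\Big).
\]
\end{prop}

\begin{proof}
The energy inequality and $W\in L^\infty(H^1)$ show that $\cE$ is bounded. Hence $J\in L^1(0,T)$, by \eqref{hardy}.

\textbf{Step 1: four bounds.} Young's inequality and \eqref{psi} give
\begin{equation}\label{J1}
\Big|\int m\,\nu(\rho)\dvg z\Big|\le\frac12\int\nu(\rho)|\dvg z|^2+C\|\nu(\rho)\|_1\frac{D^2}\tau .
\end{equation}
By \eqref{Pplus} and \eqref{Wbounds},
\begin{equation}\label{J2}
\Big|\int P_+(\rho)\dvg W\Big|\le C\tau^{-\frac23}\big(\cE+D^2\big).
\end{equation}
Next, write $\rho-r=\delta\zeta_R+(\rho-\zeta_R(\rho))$. We have $\zeta_R\in\cB$ and
\[
\|\rho-\zeta_R(\rho)\|_s\le\|\rho\mathbf 1_{\rho>R}\|_1^{1/2}\|\rho\|_\gamma^{1/2}\le CY .
\]
Using \eqref{prod2}, we deduce
\begin{equation}\label{J3}
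\Big|\int(\rho-r)\,a\cdot z\Big|\le CN\|a\cdot z\|_{W^{1,q'}}+CY\|a\cdot z\|_\sigma\le C\kappa\frac D{\sqrt\tau}\|z\|_{H^1}.
\end{equation}
Since $\|\rho z\|_s\le\|\rho\|_\gamma^{1/2}\|\sqrt\rho\,z\|_2$, Lemma \ref{lem:corrector} gives
\begin{equation}\label{J4}
\Big|\int\rho z\cdot\mathcal R\Big|\le C\kappa\sqrt\cE\Big(\|z\|_{H^1}+\frac D\tau\Big).
\end{equation}

\textbf{Step 2: testing by $W$.} The mass equation and its renormalized form give $\big[\int H_0(\rho)\big]_0^t=-\int_0^t\!\int\Pi(\rho)\dvg u$. Also $H_+(\rho_0)=0$. With $F_0=\nu(\rho)\dvg u-\Pi(\rho)$, the energy inequality therefore reads
\begin{equation}\label{e1}
\int\Big(\tfrac12\rho|u|^2+H_+(\rho)\Big)(t)+\int_0^t\!\!\int\big(\mu|\curl u|^2+F_0\dvg u\big)\le\frac12\int\rho_0|u_0|^2 .
\end{equation}
Let $t_0>0$. On $(t_0,T)$, the field $W$ is bounded in every $W^{1,\ell}$, $\ell<\infty$, and $\dvg W$ is bounded. By Lemma \ref{lem:corrector}, $W_t\in L^1(t_0,T;L^\sigma)$. We can thus test the momentum equation by $W$ and the mass equation by $\frac12|W|^2$. To justify this, mollify $W$ in $x$. The term with $\dvg W$ passes to the limit by dominated convergence, and the other terms by H\"older's inequality. Subtracting the two identities, we get
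\begin{equation}\label{e2}
\Big[\int\rho\big(\tfrac12|W|^2-u\cdot W\big)\Big]_{t_0}^t=\int_{t_0}^t\!\int\Big(\mu\curl u\curl W+\big(F_0-P_+(\rho)\big)\dvg W-\rho z\cdot(a+\mathcal R)\Big).
\end{equation}

The right-hand side is integrable down to $t_0=0$. Indeed, $\sqrt{\nu(\rho)}\dvg W\in L^2(L^2)$ by \eqref{identities} and the assumption $\lambda(\rho)\in L^1(L^1)$. For the remaining terms we use \eqref{J2}--\eqref{J4} and $ra\in L^2(L^2)$.

Now take $t_0=t_n$ as in Lemma \ref{lem:shift}(d). As $t\to0$, $\delta g$ is bounded in $L^2$ and tends to $0$ in $L^1$. So $\psi(t_n)\to0$ and $W(t_n)\to U_*$ in every $L^\ell$, $\ell<\infty$. Since $\rho_0U_*=\rho_0u_0$, the bracket in \eqref{e2} at time $t_n$ tends to $-\frac12\int\rho_0|u_0|^2$. Adding \eqref{e1} and \eqref{e2} gives
\[
\cE(t)+\int_0^t\!\!\int\big(\mu\curl u\curl z+F_0\dvg z\big)\le-\int_0^t\!\!\int\Big(P_+(\rho)\dvg W+\rho z\cdot(a+\mathcal R)\Big).
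\]

\textbf{Step 3: the cancellation.} We have $\curl u=\omega+\curl z$ and, by \eqref{identities}, $F_0=G+\nu(\rho)(\dvg z-m)$. By Lemma \ref{lem:shift}(a),
\[
\int\big(\mu\,\omega\curl z+G\dvg z\big)=-\int ra\cdot z .
\]
Consequently
\[
\begin{split}
\cE(t)+\int_0^t\!\!\int\big(\mu|\curl z|^2&+\nu(\rho)|\dvg z|^2\big)\\
&\le\int_0^t\!\!\int\Big(m\,\nu(\rho)\dvg z-P_+(\rho)\dvg W-(\rho-r)\,a\cdot z-\rho z\cdot\mathcal R\Big).
\end{split}
\]
Inserting \eqref{J1}--\eqref{J4} and using $\nu\ge2\mu$, we obtain \eqref{rel}.
\end{proof}

\section{Existence and uniqueness of solutions}

We first prove uniqueness, and then construct a regular solution by approximation.

\begin{proof}[Proof of Theorem \ref{thm:ws}]
We keep the notation of Section \ref{sec:comp}. Multiply \eqref{rel} at time $\tau$ by $-(w^2)'(\tau)\ge0$ and integrate over $(0,t)$. Then add \eqref{rel} at time $t$, multiplied by $w^2(t)$. By Fubini's theorem, for almost every $t$,
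\[
w^2(t)\cE(t)+\mu\int_0^tw^2\|\n z\|_2^2\,d\tau\le C\int_0^tw^2J\,d\tau .
\]
Define the finite quantity
\[
\cX(t)^2=\operatorname*{ess\,sup}_{(0,t)}\,w^2\cE+\int_0^tw^2\|z\|_{H^1}^2\,d\tau .
\]
By \eqref{poincare}, $\cX(t)^2\le C\int_0^tw^2J$. We estimate each term of $J$ by \eqref{hardy} and the Cauchy--Schwarz inequality, and obtain
\[
\cX(t)^2\le C\eta(t)\big(\cX(t)+e^{-p}\big)^2,\qquad
\eta(t)=\int_0^t\|\nu(\rho)\|_1\,d\tau+t^{\frac13}+\|\kappa\|_{L^2(0,t)} .
\]
Neither $C$ nor $\eta$ depends on $p$, and $\eta(t)\to0$ as $t\to0$. Choose $t_1>0$ such that $C\eta(t_1)\le\frac14$ and $3C_1t_1^{1/3}\le\frac12$. Then $\cX(t_1)\le e^{-p}$, and $w\ge e^{-p/2}$ on $[0,t_1]$. Together with \eqref{hardy}, this shows that
\[
\|z\|_{L^2(0,t_1;H^1)}+\sup_{(0,t_1]}N\le Ce^{-p/2}\qquad\text{for every }p\ge2 .
\]
Letting $p\to\infty$, we get $z=0$ and $N=0$ on $(0,t_1)$. The choice $b(\xi)=\xi/(1+\xi)$ gives $\rho=r$. Hence $\psi=0$ and $u=U$.

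Let $t^*$ be the supremum of the times up to which the two solutions agree, and suppose that $t^*<T$. By continuity in time, they have the same density and momentum at $t^*$. By Lemma \ref{lem:shift}(d), the energy balance holds with equality on $[0,t^*]$. Subtracting it from the energy inequality, we see that $(\rho,u)$ is a finite energy solution on $[t^*,T]$ with data $(r,U)(t^*)$. The solution $(r,U)$ is regular on that interval. The argument above, started at $t^*$, contradicts the definition of $t^*$.
\end{proof}

For existence we need a compactness statement. Its proof is a simple case of the argument of Lions \cite{Lions}.

\begin{lem}\label{lem:compact}
Let $(\rho^n,u^n)$ be regular solutions on $[0,T]$ for which \eqref{class} is uniformly bounded. Assume that $\rho_0^n\to\rho_0$ in $L^1$ and $u_0^n\rightharpoonup u_0$ in $H^1$. Then a subsequence converges in $C([0,T];L^p)\times L^2(H^1)$, for all $p<\infty$, to a regular solution with data $(\rho_0,u_0)$ that obeys the same bound.
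\end{lem}

\begin{proof}
By Lemma \ref{lem:shift}(c) and the Aubin--Lions lemma, a subsequence of $(u^n,G^n)$ converges to some $(u,G)$, uniformly on $[t_0,T]\times\T$ for each $t_0>0$. It also converges in $L^2(L^2)$, being bounded in $L^\infty(L^2)$. By the equations, we may assume that $\rho^n\to\rho$ and $\rho^nu^n\to\rho u$ in $C_w([0,T];L^2)$. The limit solves the mass equation. By the theory of DiPerna and Lions \cite{DL}, it is a renormalized solution, and $\rho\in C([0,T];L^2)$.

Put $d_n=\rho^n-\rho$ and $h(t,x,\xi)=(G+P(\xi))/\nu(\xi)$. Then $\dvg u^n-h(\rho^n)\to0$ in $L^2(L^2)$. For bounded $\xi$ we have $|h|+|\partial_\xi h|\le Ct^{-2/3}$. We subtract the equations for $(\rho^n)^2$ and $\rho^2$, and use the weak convergence of $d_n$ and of $\dvg u^n$. Uniformly in $t$, this gives
\[
\|d_n(t)\|_2^2=o(1)-\int_0^t\!\!\int\big((\rho^n)^2-\rho^2\big)h(\rho^n).
\]
The integrand equals
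\[
d_n(\rho^n+\rho)\big(h(\rho^n)-h(\rho)\big)+d_n^2\,h(\rho)+2\rho\,h(\rho)\,d_n ,
\]
and the last term contributes $o(1)$. Thus
\[
\|d_n(t)\|_2^2\le o(1)+C\int_0^t\tau^{-\frac23}\|d_n\|_2^2\,d\tau .
\]
By Gronwall's lemma, $\rho^n\to\rho$ in $C([0,T];L^2)$, and hence in $C([0,T];L^p)$ for all $p<\infty$.

It follows that $\dvg u^n\to h(\rho)$ in $L^2(L^2)$, so $G$ is the effective flux of $(\rho,u)$. Moreover, $\|\omega^n-\omega\|_2^2\le\|\omega^n-\omega\|_{H^1}\|u^n-u\|_2$. Hence $u^n\to u$ in $L^2(H^1)$. We can now pass to the limit in the momentum equation and in the energy inequality. The material derivatives of $u^n$ and $G^n$ converge in the sense of distributions, and the bound for \eqref{class} follows by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tilde\rho_0^n$ and $u_0^n$ be mollifications of $\rho_0$ and $u_0$ at scale $1/n$, and set $\rho_0^n=(1-\frac1n)\tilde\rho_0^n+\frac1n$. These data are smooth, with positive density of mass one, and
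\[
\|\rho_0^n\|_\infty\le\|\rho_0\|_\infty,\qquad \|u_0^n\|_{H^1}\le\|u_0\|_{H^1}.
\]
By Proposition \ref{prop:known} and Appendix \ref{app:smooth}, they generate global smooth solutions. By Proposition \ref{prop:weighted}, \eqref{class} is bounded uniformly in $n$. Lemma \ref{lem:compact} then provides a regular solution with data $(\rho_0,u_0)$ and with the stated bound. It satisfies \eqref{energy} by Lemma \ref{lem:shift}(d). By Theorem \ref{thm:ws}, every finite energy solution with these data coincides with it.

For a sequence of data as in the last part of the theorem, \eqref{class} is uniformly bounded. By Lemma \ref{lem:compact} and uniqueness, every subsequence of the solutions has a further subsequence converging to $(\rho,u)$. So the whole sequence converges.
\end{proof}

\appendix

\section{Auxiliary results}

We collect here the inequalities and the chain rule used above.

\begin{lem}
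If $\rho\ge0$ and $\int\rho=1$, then
\begin{equation}\label{poincare}
\|v\|_{H^1}\le C\big(\|\n v\|_2+\|\sqrt\rho\,v\|_2\big),
\end{equation}
with $C$ depending only on $\gamma$ and a bound for $\|\rho\|_\gamma$. Moreover,
\begin{align}
\|F\varphi\|_{W^{1,q'}}&\le C\big(\|F\|_\infty+\|\n F\|_2\big)\|\varphi\|_{W^{1,q'}},\label{prod1}\\
\|F\varphi\|_{W^{1,q'}}&\le C\|F\|_{H^1}\|\varphi\|_{W^{1,s}}.\label{prod2}
\end{align}
\end{lem}

\begin{proof}
The mean $\bar v$ satisfies $|\bar v|\le|\int\rho v|+\|\rho\|_\gamma\|v-\bar v\|_{\gamma'}$, which gives \eqref{poincare}. For the products, note that $1<q'<s<2$. By H\"older's inequality and Sobolev embedding, $\|\varphi\n F\|_{q'}\le C\|\n F\|_2\|\varphi\|_{W^{1,q'}}$. The terms $F\varphi$ and $F\n\varphi$ are bounded in $L^{q'}$ by $C\|F\|_\infty\|\varphi\|_{W^{1,q'}}$. Since $1/q'=1/q+1/s$, they are also bounded by $C\|F\|_q\|\varphi\|_{W^{1,s}}$.
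\end{proof}

\begin{lem}\label{lem:chain}
Let $(\rho,u)$ be a finite energy solution. Let $\Phi\in C^1([t_0,t]\times\T\times[0,\infty))$, and assume that $\Phi$, $\partial_t\Phi$, $\n_x\Phi$ and $\xi\partial_\xi\Phi$ are bounded. Then
\[
\Big[\int\Phi(\rho)\Big]_{t_0}^t=\int_{t_0}^t\!\int\big(\partial_t\Phi+u\cdot\n_x\Phi+\Phi^\sharp\dvg u\big)(\rho).
\]
\end{lem}

\begin{proof}
For $\Phi=\varphi(t,x)\,b(\zeta_k(\xi))$ with smooth $\varphi$ and $b$, this follows from Definition \ref{def:weak}(iii) and $\rho\in C([0,T];L^1)$. Finite sums of products $\varphi b$ are dense in $C^1([t_0,t]\times\T\times[0,3k])$. So the identity holds for $\Phi(t,x,\zeta_k(\xi))$. By concavity, $\xi\zeta_k'\le\zeta_k$. All integrands are therefore bounded by $C(1+|u|+|\dvg u|)$, uniformly in $k$, and we may let $k\to\infty$.
\end{proof}

\section{Smoothness of the approximate solutions}\label{app:smooth}

We check that the solution of Proposition \ref{prop:known} is smooth if the data are smooth and $\rho_0>0$.

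The classical local theory for hyperbolic--parabolic systems \cite{VH} provides a smooth solution on a maximal interval $[0,T_*)$. It coincides there with the strong solution. Suppose that $T_*<\infty$. By Proposition \ref{prop:known} and smoothness near $t=0$, we have $\n u\in L^2(0,T_*;L^\infty)$ and $\n\rho\in L^\infty(0,T_*;L^4)$. In particular $\rho$ stays in a compact subset of $(0,\infty)$.

Write the momentum equation as
\[
u_t+u\cdot\n u+\n H'(\rho)=\dvg\big(\rho^{-1}\bA\n u\big)-(\bA\n u)\n\rho^{-1},
\]
and perform the $H^k$ energy estimate, $k\ge3$. The commutators with the viscous coefficients and the last term involve products $\partial^{\alpha_1}\n c(\rho)\,\partial^{\alpha_2}\n u$, with $c$ smooth and $|\alpha_1|+|\alpha_2|\le k-1$. By Moser's inequalities, their $L^2$ norms are at most
\[
C\big(\|\n\rho\|_4\|u\|_{W^{k,4}}+\|\rho\|_{H^k}\|\n u\|_\infty\big),
\]
and $\|u\|_{W^{k,4}}^2\le C\|u\|_{H^k}\|u\|_{H^{k+1}}$. The mass equation gives
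\[
\frac d{dt}\|\rho\|_{H^k}^2\le C\|\n u\|_\infty\|\rho\|_{H^k}^2+C\|\rho\|_{H^k}\|\n u\|_{H^k}.
\]
After absorbing $\|\n u\|_{H^k}^2$ into the viscous term, we obtain
\[
\frac d{dt}\|(\rho,u)\|_{H^k}^2\le C_k\big(1+\|\n u\|_\infty^2\big)\|(\rho,u)\|_{H^k}^2 .
\]
All Sobolev norms thus remain bounded up to $T_*$, and the density stays away from zero. This contradicts the maximality of $T_*$.

\end{document}
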